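# The Ising magnetization field determines its interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the continuum magnetization field of the critical planar Ising model determines the spin interfaces, and does so locally. This applies to the nested CLE₃, to the Dobrushin SLE₃, and to the massive SLE₃ produced by a near-critical magnetic field. It solves the main open problem of Cahen, Garban and Sepúlveda. We also prove that the field is Markov in the sense of Nelson, and that $n^{1/4}$ is the threshold number of randomly sampled spins needed to locate the interfaces in an $n\times n$ box.

## 1. Introduction

### 1.1 Previous results

The rescaled spins of the critical planar Ising model converge to a random distribution $\Phi$, the magnetization field [CGN, CHI]. The interfaces converge to SLE₃ [CDHKS] and to the nested CLE₃ [BH].

Papon [P] proved that in a near-critical magnetic field the Dobrushin interface converges to a massive SLE₃. She proposed a coupling of $\Phi$ with SLE₃ like that of the Gaussian free field with SLE₄. The central property of the Gaussian coupling is that the field determines the curve [D, SS].

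For the Ising model, the best previous result goes in the opposite direction. Cahen, Garban and Sepúlveda [CGS] proved that $\Phi$ is a measurable function of the nested CLE₃. They conjectured the converse and posed it as their main open question [CGS, Open Problem 1]. We prove it here.

### 1.2 Setting

Let $\Omega\subset\mathbb C$ be a domain. Let $\Omega_\delta\subset\delta\mathbb Z^2$ be finite sets that eventually contain the lattice points of each compact subset of $\Omega$. Let $\sigma=\sigma^\delta$ be the Ising model on $\Omega_\delta$ at $\beta=\beta_c$, with arbitrary fixed spins outside $\Omega_\delta$. Put
$$\Phi_\delta(f)=\delta^{15/8}\sum_x f(x)\sigma_x .$$

*Interfaces* consist of the dual edges between unequal spins. They are oriented with plus on the left, and turn left whenever there is a choice. An *arc* is a curve obtained by following an interface for some time. Let $d$ be the uniform distance between curves modulo increasing reparametrization.

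A *test* $(\eta,a)$ is an oriented polygonal curve $\eta$ with rational vertices, together with a rational $a>0$ such that $10a<\min(\operatorname{diam}\eta,\operatorname{dist}(\eta,\Omega^c))$. We record the interfaces through the countable family
$$X_{\eta,a}(\sigma)=a\wedge\inf\{d(\pi,\eta):\pi\text{ an arc of }\sigma\}.$$
A *scaling limit* is a subsequential limit in law $(\Phi,X)$ of $(\Phi_\delta,X(\sigma^\delta))$, with $\Phi\in H^{-2}_{\rm loc}(\Omega)$. Tightness follows from (2.2) below.

For open $U\subset\Omega$, let $\mathcal F_U$ be the completed σ-algebra generated by $\Phi(f)$, $f\in C_c^\infty(U)$. For relatively closed $A\subset\Omega$, let $\mathcal F_A=\bigcap\mathcal F_V$, the intersection being over open $V\supset A$.

### 1.3 New results

**Theorem 1 (local reconstruction).** In every scaling limit, $X_{\eta,a}$ is $\mathcal F_U$-measurable whenever $U\subset\Omega$ is open and $\operatorname{dist}(\eta,U^c)>10a$.

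**Theorem 2 (CLE₃ and SLE₃).** Let $\Omega$ be a Jordan domain, discretized as in [BH] for (a) and as in [CDHKS] for (b). Take any joint limit of the field and the interfaces.

- (a) For plus boundary conditions, the nested CLE₃ is a measurable function of $\Phi$.
- (b) For Dobrushin boundary conditions, the SLE₃ is a measurable function of $\Phi$.
- (c) The limiting interfaces remain measurable functions of the limiting field if the lattice measures are reweighted by densities bounded in $L^2$. In particular, Papon's massive SLE₃ is a function of the near-critical magnetization field.

With [CGS], part (a) says that the field and the nested CLE₃ generate the same σ-algebra. That paper works on the triangular lattice. The continuum coupling is the same up to the normalization of $\Phi$, since both objects are read off from the coloured CLE$_{16/3}$; see [CGS, §1]. Our proofs do not use [CGS].

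**Theorem 3 (Markov property).** Let $U$ be open. Suppose that $\overline U$ is a compact subset of $\Omega$, or that $\Omega=\mathbb C$. In every scaling limit, $\mathcal F_{\overline U}$ and $\mathcal F_{\Omega\setminus U}$ are conditionally independent given $\mathcal F_{\partial U}$.

Thus the full-plane field satisfies Nelson's Markov axiom [Nel], including for half-planes. A Markov property is also derived in [CGS] from the coupling with the loops. To our knowledge Nelson's property, which conditions on the field alone, was not known.

**Theorem 4 (sampling threshold).** In Theorem 2(a) or (b), let $\Omega$ be the unit square and $\delta=1/n$. Reveal each spin independently with probability $m_n/n^2$, and call the resulting data $Y$.

- If $m_n/n^{1/4}\to\infty$, there is an estimator based on $Y$ whose distance to the loop ensemble, respectively to the Dobrushin interface, tends to $0$ in probability.
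- If $m_n/n^{1/4}\to0$, then $\mathbb E|\mathbb P(A\mid Y)-\mathbb P(A)|\to0$ uniformly over events $A$ depending on $\sigma$.

### 1.4 The method

Reveal each spin with probability $t\delta^{7/4}$, and draw a second configuration with the same revealed spins. The two configurations differ on clusters that carry independent signs.

The main step shows that these clusters are small when $t$ is large. A variance bound limits the size of a cluster to that of a straight chain of blocks of side $t^{-4/7}$. A long cluster must gain mass in a positive fraction of the blocks it visits, and it is much more tortuous than a straight chain. So long clusters are unlikely.

Flipping the small clusters does not move the interfaces, because the four-arm exponent exceeds 2. Finally, in the limit the revealed spins carry only the information in $\Phi$.

The two-replica representation goes back to [CMR]. The idea of playing a variance bound against tortuosity comes from work on the random field Ising model [DX, AHP]. Here the disorder is sampled from the configuration itself, so it is not independent, but each replica is exactly critical. Section 6 is related to the second-moment method of [CSZ]. Estimation of the total magnetization from a sparse sample appears in [GP].

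## 2. Known estimates

Constants $c,C$ may change from line to line. In (K1)–(K4) we use lattice units. Write $\Lambda_n=[-n,n]^2\cap\mathbb Z^2$. Let $\mu_W^\xi$ be the critical measure on $W$ with boundary spins $\xi$. Let $\mu$ and $\phi$ be the infinite-volume critical Ising and FK-Ising measures.

**(K1) Critical estimates** [DHN, CHI]. Open and dual FK circuits in $\Lambda_{2n}\setminus\Lambda_n$ have probability at least $c$, for large $n$ and all boundary conditions. Moreover,
$$\phi(0\leftrightarrow\partial\Lambda_n)\ge cn^{-1/8},\qquad \mu^+_{\Lambda_n}[\sigma_0]\le Cn^{-1/8},\qquad \mu[\sigma_0\sigma_x]\sim C|x|^{-1/4}.$$

**(K2) Classical inequalities.** For products of spins, $|\mu_W^\xi[\sigma_A]|\le\mu_W^+[\sigma_A]$, and the right side decreases with $W$ [G]. Even correlations under $\mu_W^+$ are at most those of the centred Gaussian vector with covariance $\mu_W^+[\sigma_x\sigma_y]$. This is Newman's inequality [New], applied after merging the boundary into one vertex.

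Putting disjoint plus boxes around $x$ and $y$ gives
$$|\mu_W^\xi[\sigma_x\sigma_y]|\le C\min\{1+|x-y|,\operatorname{dist}(x,W^c),\operatorname{dist}(y,W^c)\}^{-1/4}.\tag{2.1}$$
Hence, for $f$ supported in a compact $K\subset\Omega$ and small $\delta$,
$$\mathbb E\,\Phi_\delta(f)^2\le C_K\,\delta^2\sum_xf(x)^2.\tag{2.2}$$

**(K3) The Ding–Song–Sun inequality** [DSS]. In a ferromagnetic Ising model, boundary influence and covariances are largest at zero external field. In particular, for every set $T$ and all $W,\xi$,
$$\mu^+_{\Lambda_n}[\sigma_0\mid\sigma|_T=+]-\mu^-_{\Lambda_n}[\sigma_0\mid\sigma|_T=+]\le2\mu^+_{\Lambda_n}[\sigma_0],\qquad \operatorname{Cov}_{\mu_W^\xi}(\sigma_x,\sigma_y)\le\mu[\sigma_x\sigma_y].$$

**(K4) Mixing.** If $A$ depends on the spins in $\Lambda_n$, then $C^{-1}\mu(A)\le\mu^\xi_{\Lambda_{2n}}(A)\le C\mu(A)$ for all $\xi$.

We recall why. Let $Z(\xi,\chi)$ be the partition function of the annulus with outer spins $\xi$ and inner spins $\chi$. By FKG, the ratio $Z(\xi,\chi)Z(-,-)/[Z(\xi,-)Z(-,\chi)]$ increases in $\xi$ and $\chi$. It therefore lies between $1$ and $(Z(+,+)/Z(+,-))^2$. The quantity $Z(+,-)/Z(+,+)$ is the wired FK probability that no open path crosses the annulus, so it is at least $c$. Thus $Z(\xi,\chi)$ factorizes up to a constant, which gives the claim.

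**(K5) Arms.** Consider the annulus with centre $z$ and radii $r<R$, in macroscopic units.

- $A_1(z;r,R)$ is the event that it is crossed by an interface or by a monochromatic path, with diagonal steps allowed.
- $A_4(z;r,R)$ is the event that it has four interface crossings, or four nearest-neighbour arms of alternating signs.

There is $\alpha\in(0,1/4)$ such that, for $r\ge\delta$,
$$\mu(A_1)\le C(r/R)^\alpha,\qquad \limsup_{\delta\to0}\mu(A_4)\le C(r/R)^{5/2}.$$
By (K4), the same bounds hold for $\sigma^\delta$ given the spins outside $B(z,4R)$, if the closure of this disc lies in $\Omega$.

The first bound is the standard consequence of the circuit estimates in (K1). The second is Wu's four-arm exponent $21/8>5/2$ [W, Theorem 1.2 and §5.3].

Wu's result concerns arms. To pass to interfaces, use (K4) to work with plus boundary conditions. By [BH], left-turning and right-turning loops converge to the same ensemble of disjoint simple loops. The former are bordered by nearest-neighbour plus paths, and the latter by nearest-neighbour minus paths. So, up to an event of probability $o(1)$, four interface crossings give four alternating arms from radius $2r$ to $R/2$.

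**(K6) Tortuosity.** Fix a compact $K\subset\Omega$ and $r,M>0$. Consider the event that some monochromatic nearest-neighbour path in $K$ of diameter at least $r$ is covered by $M/\varepsilon$ squares of side $\varepsilon$. Its probability tends to $0$ as $\delta\to0$ and then $\varepsilon\to0$.

This follows from [AB, Theorem 1.3], which gives a lower bound of order $\varepsilon^{-b}$ on the covering number, in probability, for some $b>1$. Its hypothesis is that $j$ well-separated rectangles of a fixed large aspect ratio are all traversed lengthwise with probability exponentially small in $j$. This holds by the conditional bound on $A_1$.

## 3. Two replicas

A *window* $O$ is a finite union of half-open dyadic squares with $\overline O\subset\Omega$. Write $O_\delta=O\cap\delta\mathbb Z^2$ and $\mathcal F_O=\mathcal F_{\operatorname{int}O}$.

Fix a window and $t>0$. Reveal each site of $O_\delta$ independently with probability
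$$s=t\delta^{7/4}.$$
Set $Y_x=\sigma_x$ if $x$ is revealed, and $Y_x=0$ otherwise. Let $\sigma'$ be a conditionally independent copy of $\sigma$ given $Y$. Put
$$u=\tfrac12(\sigma+\sigma'),\qquad\tau=\tfrac12(\sigma-\sigma').$$

Mark each edge independently with probability $1-e^{-4\beta}$. Call $xy$ *open* if it is marked and $\tau_x=\tau_y\ne0$. A *cluster* is a component of $\{\tau\neq0\}$ under open edges. On a cluster $D$, the function $\sigma=\tau$ takes a constant value $\tau(D)$, its *sign*. Let $\mathcal G$ be generated by $Y$, $u$ and the set of open edges.

**Lemma 3.1.** Given $\mathcal G$, the cluster signs are independent and uniform. Moreover,
$$\mathbb E\sum_D|D\cap O_\delta|^2\le|O_\delta|/s.\tag{3.1}$$

*Proof.* We have $\sigma_x\sigma_y+\sigma'_x\sigma'_y=2u_xu_y+2\tau_x\tau_y$. The set $\{u=0\}$ contains no revealed site and no boundary site. So, given $(Y,u)$, $\tau$ is a free zero-field Ising model on $\{u=0\}$ at inverse temperature $2\beta$. The open edges are its Edwards–Sokal configuration. This proves the first claim.

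Let $M_O=\sum_{O_\delta}\sigma_x$. The left side of (3.1) equals $\mathbb E(\sum_{O_\delta}\tau_x)^2=\frac12\mathbb E\operatorname{Var}(M_O\mid Y)$. The estimator $s^{-1}\sum Y_x$ of $M_O$ has mean square error at most $|O_\delta|/s$. ∎

Write $\langle\sigma,\tilde\sigma\rangle_W=\sum_{x\in W}\sigma_x\tilde\sigma_x$.

**Lemma 3.2.** There is $c_0>0$ with the following property. Let $W$ be a lattice rectangle with at most $n$ sites per side. Let $\sigma,\tilde\sigma$ be independent critical configurations on $W$, with any two boundary conditions. Then
$$\mathbb E\exp\big(c_0n^{-7/4}|\langle\sigma,\tilde\sigma\rangle_W|\big)\le4.$$

*Proof.* Let $G(x,y)=\mu_W^+[\sigma_x\sigma_y]$. By (2.1), $\operatorname{tr}G^2\le Cn^{7/2}$. Let $\psi,\tilde\psi$ be independent centred Gaussian vectors with covariance $G$. By (K2), each even moment of $\langle\sigma,\tilde\sigma\rangle_W$ is at most the same moment of $\langle\psi,\tilde\psi\rangle_W$. With $\lambda=c_0n^{-7/4}$, the expectation is therefore at most
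$$2\,\mathbb E\cosh(\lambda\langle\psi,\tilde\psi\rangle_W)=2\det(1-\lambda^2G^2)^{-1/2}\le2(1-\lambda^2\operatorname{tr}G^2)^{-1/2}.$$
This is at most $4$ for small $c_0$. ∎

Let $\nu$ be the product measure with marginals $\nu(0)=1-s$ and $\nu(\pm1)=s/2$. For $V\subset O_\delta$, the law of $Y|_V$ given $\sigma$ has $\nu$-density $L(\sigma,y)=\prod_{x\in V}(1+\sigma_xy_x)$. Also
$$\int L(\sigma,y)L(\tilde\sigma,y)\,d\nu(y)=\prod_{x\in V}(1+s\sigma_x\tilde\sigma_x)\le e^{s\langle\sigma,\tilde\sigma\rangle_V}.\tag{3.2}$$

The next lemma transfers estimates from independent replicas to our dependent ones.

**Lemma 3.3.** Suppose $2s(4m+1)^{7/4}\le c_0$. Let $B_1,\dots,B_j\subset O_\delta$ be disjoint, non-adjacent translates of $\Lambda_{2m}$. Let $E_i$ depend on $\sigma,\sigma'$ and the marks in the translate of $\Lambda_m$ concentric with $B_i$. Suppose each $E_i$ has probability at most $p$ when the replicas are independent with law $\mu$. Then, for the replicas above,
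$$\mathbb P(E_1\cap\dots\cap E_j)\le2(Cp)^{j/4},$$
where $C$ is an absolute constant.

*Proof.* Put $V=\bigcup B_i$ and $E=\bigcap E_i$. Condition on $Y$ outside $V$. The resulting law $\bar\mu$ of $\sigma$ still satisfies the critical Gibbs property in $V$.

Let $Z(y)=\bar\mu[L(\cdot,y)]$. The law of $(\sigma,\sigma',Y|_V)$ is
$$\bar\mu(\sigma)\bar\mu(\sigma')\,\frac{L(\sigma,y)L(\sigma',y)}{Z(y)}\,\nu(y).$$
Since $Y|_V$ has density $Z$, we have $\mathbb P(Z(Y|_V)\le\theta)\le\theta$. By (3.2), averaging also over the marks,
$$\mathbb P(E)\le\theta+\theta^{-1}(\bar\mu\otimes\bar\mu)\big[\mathbf 1_Ee^{s\langle\sigma,\sigma'\rangle_V}\big].$$

Under $\bar\mu\otimes\bar\mu$, condition on both configurations outside $V$. The boxes become independent. By Cauchy–Schwarz, (K4) and Lemma 3.2, each contributes a factor at most $(Cp)^{1/2}$. Take $\theta=(Cp)^{j/4}$. ∎

## 4. The clusters are small

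**Proposition 4.1.** For every compact $K\subset\operatorname{int}O$ and every $r>0$,
$$\lim_{t\to\infty}\limsup_{\delta\to0}\mathbb P(\text{some open path in }K\text{ has diameter}\ge r)=0.$$

We first show that open paths are accompanied by magnetization of their own sign. The sign symmetry then converts this magnetization into cluster mass.

### 4.1 Magnetization above a crossing

Use lattice units, and let $R=[n,3n]\times[-3n,3n]$. A *crossing* is a simple lattice path in $R$ that joins the two vertical sides and meets them only at its endpoints. It divides the strip $[n,3n]\times\mathbb R$ into a part above and a part below.

Write $\pi'\le\pi$ if no point of $\pi'$ lies above $\pi$. Disjoint crossings are ordered. The union of two crossings contains their lower and upper envelopes, which are again crossings.

An open crossing $\pi$ is *exposed* if, for every other open crossing $\pi'\le\pi$ of the same sign, there is an open crossing $\pi''$ of the opposite sign with $\pi'\le\pi''\le\pi$. Whether $\pi$ is exposed depends only on the marks and on the spins in $R$ on or below $\pi$.

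Fix an integer $N$ and put $k=\lfloor n/N\rfloor$. Take consecutive intervals $I_1,\dots,I_N$ of $k$ integers in $[3n/2,5n/2]$. Let $y_i$ be the greatest height of $\pi$ over the columns $I_i$. Define the set of sites
$$S(\pi)=\bigcup_{i=1}^NI_i\times\{y_i+1,\dots,y_i+k\},$$
which lies above $\pi$. Given $\kappa>0$, call $R$ *bad* if some exposed crossing satisfies
$$\tau(\pi)\sum_{x\in S(\pi)}\tau_x<\kappa n^{15/8}.\tag{4.1}$$
This event depends only on the data in $\Lambda_{4n}$.

**Lemma 4.2.** For every $p>0$ there are $N$ and $\kappa>0$ such that, for all large $n$, $R$ is bad with probability at most $p$ when $\sigma,\sigma'$ are independent with law $\mu$.

*Proof. Step 1: there are few exposed crossings.* Suppose two distinct exposed crossings meet. They have the same sign. Their lower envelope meets both and differs from at least one of them. No crossing of the opposite sign can separate it from that one, a contradiction. So exposed crossings are disjoint and ordered.

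If there are more than $J$ of them, the definition provides $J$ ordered open crossings with alternating signs. These are monochromatic in $\sigma$. Consider their lowest points on the vertical midline of $R$. Three consecutive crossings meet one segment of length at most $12n/(J-2)$.

The middle crossing separates the other two. So there are four alternating arms from distance $Cn/J$ to distance $n/2$ around one of $CJ$ fixed points. By (K5), the probability is at most $CJ^{-3/2}+o(1)$. Fix $J$ so that this is below $p/2$ for large $n$.

*Step 2: one exposed crossing.* Fix a crossing $\pi$. Let $W$ be the set of sites of $[n,3n]\times[-3n,5n]$ above $\pi$. The event that $\pi$ is the $j$-th lowest exposed crossing, with a given sign, is determined by the marks and the spins outside $W$.

Condition on these data, and suppose by symmetry that the sign is plus. The replicas are independent Ising models in $W$, with $\sigma=+$ and $\sigma'=-$ on $\pi$.

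Let $x\in S=S(\pi)$ and $\Lambda=x+\Lambda_{\lfloor n/4\rfloor}$. The component of $x$ in $\Lambda\setminus\pi$ lies in $W$. By monotonicity, (K3) and (K1),
$$\mathbb E\sigma_x\ge\mu_\Lambda^-[\sigma_x\mid\sigma|_{\pi\cap\Lambda}=+]\ge\mu_\Lambda^+[\sigma_x\mid\sigma|_{\pi\cap\Lambda}=+]-Cn^{-1/8}.$$

The first term on the right is at least $\phi(x\leftrightarrow\pi\text{ in }\Lambda)$. The path $\pi$ meets $x+\Lambda_k$ and, for large $N$, leaves $x+\Lambda_{4k}$. So an FK circuit in $x+(\Lambda_{4k}\setminus\Lambda_{2k})$, together with an FK arm from $x$ to distance $4k$, connects $x$ to $\pi$. By FKG and (K1), this has probability at least $ck^{-1/8}$.

The same argument applies to $-\sigma'$. For large $N$ we obtain
$$\mathbb E\sum_S\tau_x\ge c|S|k^{-1/8}.$$
The set $S$ has $k$ sites in each of $Nk\asymp n$ columns. By (K3) and (K1),
$$\operatorname{Var}\sum_S\tau_x\le C\sum_{x,y\in S}(1+|x-y|)^{-1/4}\le C|S|^2n^{-1/4}.$$

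Choose $\kappa=\kappa(N)>0$ so that $\kappa n^{15/8}$ is at most half the lower bound on the mean, for all large $n$. By Chebyshev's inequality, (4.1) has conditional probability at most $C(k/n)^{1/4}\le CN^{-1/4}$.

Averaging over $\pi$ and summing over $j\le J$ gives $\mathbb P(R\text{ bad})\le p/2+CJN^{-1/4}$. Take $N$ large. ∎

We return to the dependent replicas of Section 3.

**Lemma 4.3.** On the event that some cluster $D$ contains an open crossing of $R$ and satisfies $|D\cap\Lambda_{4n}|<\kappa n^{15/8}$, we have $\mathbb P(R\text{ bad}\mid\mathcal G)\ge1/4$.

*Proof.* Choose such a $D$ in a $\mathcal G$-measurable way, and let $\pi$ be its lowest open crossing. Any other open crossing $\pi'\le\pi$ lies outside $D$, so it is disjoint from $\pi$.

If there are such crossings, let $D^*\ne D$ be the cluster of the highest one. Then $\pi$ is exposed whenever $\tau(D^*)=-\tau(D)$. The objects $\pi$, $D^*$ and $S=S(\pi)$ are $\mathcal G$-measurable, and
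$$\tau(D)\sum_S\tau_x=|D\cap S|+\tau(D)\tau(D^*)|D^*\cap S|+\sum_{D'\neq D,D^*}\tau(D)\tau(D')|D'\cap S|.$$
By Lemma 3.1, with conditional probability at least $1/4$ we have $\tau(D^*)=-\tau(D)$ and the last sum is nonpositive. Then (4.1) holds.

If there is no other open crossing below $\pi$, then $\pi$ is always exposed, and the same argument works without $D^*$. ∎

### 4.2 Proof of Proposition 4.1

Let $n=\lfloor c_1s^{-4/7}\rfloor$, where $c_1>0$ is small enough for Lemma 3.3 to apply with $m=4n$. Put $\varepsilon=n\delta$. As $\delta\to0$, we have $n\to\infty$ and $\varepsilon\to c_1t^{-4/7}$.

In lattice units, the *blocks* are the squares $nz+[0,n)^2$, $z\in\mathbb Z^2$, that meet $K$. Take $t$ so large that $r>100\varepsilon$ and all the boxes $nz+\Lambda_{8n}$ lie in $O_\delta$.

Attach to each block the four rotations of $R$ about the origin, translated by $nz$. Call the block bad if one of these rectangles is bad, with the definitions rotated and translated accordingly. A path of diameter at least $r$ that visits a block contains a crossing of one of its rectangles.

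Let $\mathcal B$ be the event that, for some $\ell\ge1/\varepsilon$, a connected set of $\ell$ blocks contains at least $\ell/16$ bad blocks. There are at most $C\varepsilon^{-2}16^\ell$ connected sets of size $\ell$, each with $2^\ell$ subsets. Among $\ell/16$ bad blocks, at least $\ell/(16\cdot18^2)$ have indices congruent modulo $18$, and Lemma 3.3 applies to these.

Fix $p$ in Lemma 4.2 to be a sufficiently small absolute constant. This fixes $N$ and $\kappa$, and gives, for small $\delta$,
$$\mathbb P(\mathcal B)\le C\varepsilon^{-2}2^{-1/\varepsilon}.\tag{4.2}$$

For $M\ge1$, let $\mathcal H\in\mathcal G$ be the event that both of the following hold:

1. Some open path in $K$ of diameter at least $r$ visits at least $M/\varepsilon$ blocks.
2. Every cluster satisfies $|D\cap O_\delta|\le\sqrt M\,n^{15/8}/\varepsilon$.

On $\mathcal H$, choose such a path. Let $D$ be its cluster and $\ell$ the number of blocks it visits. Each site lies in at most $81$ boxes $nz+\Lambda_{4n}$. So at most $81\sqrt M/(\kappa\varepsilon)$ blocks satisfy $|D\cap(nz+\Lambda_{4n})|\ge\kappa n^{15/8}$. For large $M$ this is at most $\ell/2$.

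By Lemma 4.3, the conditional mean of the fraction of visited blocks that are bad is at least $1/8$. Hence this fraction is at least $1/16$ with conditional probability at least $1/16$. Therefore
$$\mathbb P(\mathcal H)\le16\,\mathbb P(\mathcal B).$$

By (3.1), condition 2 fails with probability at most
$$\frac{|O_\delta|}{s}\cdot\frac{\varepsilon^2}{Mn^{15/4}}\le\frac{C_O}{Msn^{7/4}}\le\frac{C_O'}{M}.$$
Open paths are monochromatic in $\sigma$. By (K6), the probability that there is an open path in $K$ of diameter at least $r$ while condition 1 fails tends to $0$.

With (4.2), the iterated upper limit in the proposition is at most $C_O'/M$. Let $M\to\infty$. ∎

## 5. The sample determines the interfaces

Fix a test $(\eta,a)$ and write $X=X_{\eta,a}$. Let $r<a/100$, and let $z$ be within $2a$ of $\eta$. Define
$$\Delta_z(\sigma)=\max\{|X(\sigma)-X(\tilde\sigma)|:\tilde\sigma=\sigma\text{ outside }B(z,2r)\}.$$

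**Lemma 5.1.** $\limsup_{\delta\to0}\mathbb E\Delta_z^2\le Cr^2(r/a)^\alpha$.

*Proof.* Take $\delta\ll r$. The interfaces of $\sigma$ and $\tilde\sigma$ coincide outside $B(z,5r/2)$. An arc within distance $a$ of $\eta$ has diameter greater than $8a$. Thus $\Delta_z=0$ unless $A_1(z;3r,a)$ occurs.

We claim that, for $8r\le\rho\le a/10$,
$$\Delta_z\le2\rho\quad\text{unless }A_4(z;3r,\rho)\text{ occurs}.\tag{5.1}$$

Call a piece of interface a *passage* if it runs inside $B(z,\rho)$ from the boundary circle to the boundary circle and meets $\overline B(z,3r)$. Each passage contains two crossings of the annulus. So, outside $A_4$, $\sigma$ has at most one passage.

The portions of a passage before its first visit and after its last visit to $\overline B(z,3r)$ are common to $\sigma$ and $\tilde\sigma$. So either neither configuration has a passage, or each has exactly one, with the same initial and final portions.

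Let $\pi$ be an arc of $\sigma$ with $d(\pi,\eta)<a$. Replace each complete passage in $\pi$ by the passage of $\tilde\sigma$. Delete any incomplete passage at the beginning or end of $\pi$. The result is an arc of $\tilde\sigma$ within $2\rho$ of $\pi$. The argument is symmetric in $\sigma$ and $\tilde\sigma$, which proves (5.1).

Therefore $\Delta_z>2\rho$ implies both $A_4(z;3r,\rho)$ and $A_1(z;5\rho,a)$. Apply (K5) and sum over $\rho=8r,16r,\dots$ up to $a/10$. Since $\Delta_z\le a$,
$$\limsup_{\delta\to0}\mathbb E\Delta_z^2\le Cr^2(r/a)^\alpha+C\sum_\rho\rho^2(r/\rho)^{5/2}(\rho/a)^\alpha.$$
The sum is at most $Cr^2(r/a)^\alpha$, because $\alpha<1/2$. ∎

**Proposition 5.2.** If $\operatorname{int}O$ contains the closed $4a$-neighbourhood $K$ of $\eta$, then
$$\lim_{t\to\infty}\limsup_{\delta\to0}\mathbb E\operatorname{Var}(X(\sigma)\mid Y)=0.$$

*Proof.* Let $\mathcal E\in\mathcal G$ be the event that no open path in $K$ has diameter at least $r$. The function $X$ depends only on spins within $a+2\delta$ of $\eta$. On $\mathcal E$, every cluster containing such a spin has diameter less than $r$.

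Assign each of these clusters to a square of the $r$-grid that it meets. If the square has centre $z$, the cluster lies in $B(z,2r)$. Only the $O(r^{-2})$ centres within $2a$ of $\eta$ are used.

Given $\mathcal G$, the variable $X(\sigma)=X(u+\tau)$ is a function of independent families of signs, one family for each square. On $\mathcal E$, the Efron–Stein inequality gives
$$\operatorname{Var}(X(\sigma)\mid\mathcal G)\le\tfrac12\sum_z\mathbb E[\Delta_z(\sigma)^2\mid\mathcal G].$$

The replicas have the same conditional law given $\mathcal G$. So $\mathbb E[(X(\sigma)-X(\sigma'))^2\mid\mathcal G]$ is at most four times this variance. Hence
$$2\,\mathbb E\operatorname{Var}(X(\sigma)\mid Y)=\mathbb E(X(\sigma)-X(\sigma'))^2\le a^2\,\mathbb P(\mathcal E^c)+2\sum_z\mathbb E\Delta_z^2.$$
By Proposition 4.1 and Lemma 5.1, the iterated upper limit is at most $C_{\eta,a}r^\alpha$. Let $r\to0$. ∎

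## 6. The sample carries only the information in the field

Work along a subsequence, on a probability space where $\Phi_\delta\to\Phi$ almost surely. The revealed sets are independent of everything else.

**Proposition 6.1.** Let $F_\delta$ be uniformly bounded functions of $\sigma^\delta$ that converge almost surely to $F$. Then
$$\lim_{t\to\infty}\limsup_{\delta\to0}\big\|\mathbb E[F_\delta\mid Y]-\mathbb E[F\mid\mathcal F_O]\big\|_2=0.$$

*Proof.* Tildes denote an independent copy of the whole sequence.

*Step 1: the overlap.* We claim that $q_\delta=\delta^{7/4}\langle\sigma,\tilde\sigma\rangle_{O_\delta}$ converges in probability to an $\mathcal F_O\otimes\tilde{\mathcal F}_O$-measurable variable $q$. By additivity, we may assume for this claim that $O$ is one square, small enough for (K4) to apply.

Divide $O$ into dyadic squares $Q$ of side $\rho$. Let $P$ be the orthogonal projection onto functions constant on each $Q_\delta$. Put
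$$q_\delta^\rho=\delta^{7/4}\langle P\sigma,P\tilde\sigma\rangle_{O_\delta}=\sum_Q\frac{\Phi_\delta(\mathbf 1_Q)\tilde\Phi_\delta(\mathbf 1_Q)}{\delta^2|Q_\delta|}.$$
By (2.2), we can approximate $\mathbf 1_Q$ by test functions supported in its interior. So $q_\delta^\rho$ converges in probability to an $\mathcal F_O\otimes\tilde{\mathcal F}_O$-measurable variable $q^\rho$.

Let $G(x,y)=\mu[\sigma_x\sigma_y]$ on $O_\delta$. By (K4),
$$\mathbb E(q_\delta-q_\delta^\rho)^2\le C\delta^{7/2}\|(1-P)G(1-P)\|_{\rm HS}^2.$$
By (K1), the step functions $\delta^{-1/4}G$ converge in $L^2(O\times O)$ to $C|x-y|^{-1/4}$. So the right side tends to $0$ as $\delta\to0$ and then $\rho\to0$. Hence $q=\lim_{\rho\to0}q^\rho$ exists in probability, and $q_\delta\to q$.

We also have
$$\limsup_{\delta\to0}\mathbb Ee^{2tq_\delta}<\infty\quad\text{for every }t.\tag{6.1}$$
To see this, divide $O$ into sufficiently small dyadic squares, coloured as a chessboard. Separate the two colours by Cauchy–Schwarz. Squares of one colour are independent given all other spins, and Lemma 3.2 bounds the contribution of each by $4$.

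*Step 2: the part measurable in the field.* Let $\bar F=\mathbb E[F\mid\mathcal F_O]$. It is an $L^2$ limit of uniformly bounded Lipschitz functions of finitely many $\Phi(f)$, with $f\in C_c^\infty(\operatorname{int}O)$. A diagonal argument gives uniformly bounded functions $\bar F_\delta$ of $\sigma^\delta$ that converge to $\bar F$ in $L^2$.

For each such $f$,
$$\mathbb E\Big(\Phi_\delta(f)-\delta^{15/8}s^{-1}\sum_xf(x)Y_x\Big)^2\le\delta^{15/4}s^{-1}\sum_xf(x)^2\le C_f/t.\tag{6.2}$$
Consequently $\lim_{t\to\infty}\limsup_{\delta\to0}\|\mathbb E[\bar F_\delta\mid Y]-\bar F\|_2=0$.

*Step 3: the remainder.* Put $H_\delta=F_\delta-\bar F_\delta$ and $H=F-\bar F$. Fix $t$. By Cauchy–Schwarz in $L^2(\nu)$ and (3.2),
$$\big(\mathbb E|\mathbb E[H_\delta\mid Y]|\big)^2\le\int\mathbb E[H_\delta L(\sigma,y)]^2\,d\nu(y)=\mathbb E\Big[H_\delta\tilde H_\delta\prod_{x\in O_\delta}(1+s\sigma_x\tilde\sigma_x)\Big].$$
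Since $s^2|O_\delta|\to0$, the product equals $e^{tq_\delta+o(1)}$. By Step 1 and (6.1), the right side converges to $\mathbb E[H\tilde He^{tq}]$.

This limit is zero, because $q$ is $\mathcal F_O\otimes\tilde{\mathcal F}_O$-measurable and $\mathbb E[H\mid\mathcal F_O]=0$. As $H_\delta$ is bounded, $\mathbb E[H_\delta\mid Y]\to0$ in $L^2$. Together with Step 2, this proves the proposition. ∎

## 7. Proofs of the theorems

We use Skorokhod's theorem to realize the limits almost surely. When necessary, we pass to a further subsequence so that all the $X_{\eta,a}$ converge too.

### Proof of Theorem 1

Choose a window $O\subset U$ whose interior contains the closed $4a$-neighbourhood of $\eta$. Apply Propositions 5.2 and 6.1 to $F_\delta=X_{\eta,a}(\sigma^\delta)$. They give $X_{\eta,a}=\mathbb E[X_{\eta,a}\mid\mathcal F_O]$. ∎

### Proof of Theorem 2

By Theorem 1, it suffices in (a) and (b) to recover the curves from $X$.

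(a) Let $\Gamma$ be the limiting nested CLE₃, and let $\bar\eta$ denote $\eta$ reversed. The convergence in [BH] matches all macroscopic loops in uniform distance. Hence
$$\min(X_{\eta,a},X_{\bar\eta,a})=a\wedge\inf_\pi d(\pi,\eta),$$
where $\pi$ ranges over arcs of loops of $\Gamma$, in either orientation.

The right side is a continuous function of $\Gamma$. The loops of $\Gamma$ are simple, disjoint and contained in $\Omega$, and only finitely many exceed any given diameter. These countably many functions separate ensembles with those properties: a loop of one ensemble that is absent from another is at positive distance from all arcs of the other. By the Lusin–Souslin theorem, $\Gamma$ is a measurable function of $X$.

(b) Let $z_1,z_2$ be the marked points, labelled so that the interface $\gamma_\delta$ runs from $z_1$ to $z_2$. Its limit $\gamma$ is simple and meets $\partial\Omega$ only at its endpoints.

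Given $\gamma_\delta$, the spins on its two sides are Ising models with plus and minus boundary conditions. A loop on the plus side is bordered by a minus path, with diagonal steps allowed. The plus-side configuration, extended by plus spins, dominates $\mu$. The minus side is treated in the same way with signs exchanged. So, by (K5), the probability that some loop meets both $B(z_1,\rho)$ and $B(z_2,\rho)$ is at most $C\rho^\alpha$. By Fatou's lemma, almost surely there is $\rho>0$ such that no such loop exists for infinitely many $\delta$.

Enumerate the tests. Let $(\eta_j,a_j)$ be the first one such that $X_{\eta_j,a_j}<a_j<1/j$ and the endpoints of $\eta_j$ are within $1/j$ of $z_1$ and $z_2$ respectively. Such a test exists, since subarcs of $\gamma$ can be approximated.

For large $j$, the discrete arcs within $a_j$ of $\eta_j$ belong to $\gamma_\delta$ for infinitely many $\delta$. So $\eta_j$ is within $1/j$ of a subarc of $\gamma$ whose endpoints are within $2/j$ of $z_1$ and $z_2$. Therefore $\gamma=\lim_j\eta_j$, which is a measurable function of $X$.

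(c) Pass to a subsequence along which both the critical and the reweighted joint laws converge. Write $\mathbb E'$ for reweighted expectations. The inequality $\mathbb E'g\le C(\mathbb Eg^2)^{1/2}$, for bounded continuous $g$, passes to the limit. So the reweighted limit is absolutely continuous with respect to the critical one, and the same reconstruction map works.

For the magnetic perturbation, the density is proportional to $e^{\Phi_\delta(h)}$. It is bounded in $L^2$ under the assumptions of [P], by the proof of Proposition 3.1 there. ∎

### Proof of Theorem 3

Put $U'=\Omega\setminus\overline U$, and let $V\subset\Omega$ be an open neighbourhood of $\partial U$. Let $F,F'$ be continuous functions, bounded by $1$, of finitely many field averages supported in compact sets $K_1\subset U$ and $K_2\subset U'$ respectively. Let $F_\delta,F'_\delta$ be their lattice versions. For any window,
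$$2\operatorname{Cov}(F_\delta,F'_\delta\mid Y)=\mathbb E\big[(F_\delta(\sigma)-F_\delta(\sigma'))(F'_\delta(\sigma)-F'_\delta(\sigma'))\mid Y\big].$$

Suppose no cluster meets both $K_1$ and $K_2$. Flipping all clusters that meet $K_1$ negates the first factor and preserves the second. By Lemma 3.1,
$$\mathbb E|\operatorname{Cov}(F_\delta,F'_\delta\mid Y)|\le2\,\mathbb P(\text{an open path joins }K_1\text{ to }K_2).\tag{7.1}$$

Fix a large $\rho$. Take a window $O\subset V$ whose interior contains $\partial U\cap\overline B(0,\rho)$. A path in (7.1) must meet $\partial U$. There are two cases.

- It first meets $\partial U$ in $\overline B(0,\rho)$. Then it contains an open path of a fixed positive diameter in a fixed compact subset of $\operatorname{int}O$. Proposition 4.1 excludes this in the limit.
- It first meets $\partial U$ outside $\overline B(0,\rho)$. This is impossible for large $\rho$ if $\overline U$ is compact. If $\Omega=\mathbb C$, it has probability at most $C_{K_1}\rho^{-\alpha}$ by (K5).

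Apply Proposition 6.1 to $F$, $F'$ and $FF'$. We get
$$\mathbb E|\operatorname{Cov}(F,F'\mid\mathcal F_O)|\le C_{K_1}\rho^{-\alpha}.$$
Let the interiors of the windows increase to $V$, and then let $\rho\to\infty$. This shows that $\mathcal F_U$ and $\mathcal F_{U'}$ are conditionally independent given $\mathcal F_V$.

By partitions of unity, $\mathcal F_{\overline U}\subset\mathcal F_U\vee\mathcal F_V$ and $\mathcal F_{\Omega\setminus U}\subset\mathcal F_{U'}\vee\mathcal F_V$. So these two σ-algebras are also conditionally independent given $\mathcal F_V$.

Along the decreasing directed family of neighbourhoods $V$, the projections $\mathbb E[\,\cdot\mid\mathcal F_V]$ converge strongly in $L^2$ to $\mathbb E[\,\cdot\mid\mathcal F_{\partial U}]$. Conditional independence passes to this limit. ∎

### Proof of Theorem 4

Here all sites of the square may be revealed, and $t=m_n/n^{1/4}$.

Suppose $t\to\infty$. Consider the smallest possible expected error of an estimator, with distances truncated at $1$. If it does not tend to zero, take a subsequence along which it stays bounded below and the field and interfaces converge jointly.

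By Theorem 2, the limiting interfaces can be approximated in probability by finitely valued functions of finitely many averages $\Phi(f_i)$. These functions can be chosen almost surely continuous at the vector of averages. Substituting the estimators from (6.2) gives an arbitrarily small limiting error, a contradiction.

Suppose $t\to0$. For any event $A$, (3.2) and Lemma 3.2 give
$$\int\big(\mathbb E[\mathbf 1_AL(\sigma,y)]-\mathbb P(A)\big)^2d\nu(y)\le\mathbb E\big(e^{s\langle\sigma,\tilde\sigma\rangle}-1\big)_+\longrightarrow0,$$
where $\tilde\sigma$ is an independent copy of $\sigma$. Apply this to $A$ and to the whole space. We obtain, uniformly in $A$,
$$\mathbb E|\mathbb P(A\mid Y)-\mathbb P(A)|=\int\big|\mathbb E[\mathbf 1_AL]-\mathbb P(A)\,\mathbb E[L]\big|\,d\nu\longrightarrow0.\qquad∎$$
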